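# A Cyclic Entailment Procedure for Word Equations with Negated Containment

Claude

*Autonomous unpublished manuscript*

**Abstract.** String solvers combine word equations, regular membership and substring containment. Boolean combinations of the first two are decidable by the work of Makanin and Schulz. Negated containment hides a universal quantifier, and the known decision procedures for it restrict the languages, the equations or the number of such constraints.

We prove that the unrestricted combination is decidable in exponential space. More generally, we decide entailments between string constraints whose consequents use each existential variable once. Allowing one variable to occur twice makes the problem undecidable. The procedure builds cyclic proofs without back-tracking. Case analysis on the antecedent yields a normal form in which the consequent can be transformed without choosing a witness.

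## 1 Introduction

Verification conditions for text-processing programs contain word equations, regular constraints, and predicates such as contains(Y, X), which says that X is a factor of Y. Equations are decidable [16], also with regular constraints [19], and this combination is PSPACE-complete [6, 17]. A positive occurrence of contains is just an equation Y = UXW with fresh U and W. A negative occurrence amounts to an entailment

$$\Phi \models \exists U,W.\ Y=UXW .$$

The same negation is hidden in the operation replace, which rewrites the *first* occurrence of one string in another. Entailment with arbitrary existential consequents is undecidable [7].

As far as we know, it has remained open whether word equations are decidable together with negated containment. There are procedures for flat languages [1, 5]. The strongest result we know for general regular languages is due to Havlena, Hečko, Holík and Lengál [9]. They decide one negated containment under regular constraints, and deduce decidability in combination with chain-free equations.

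We allow any number of negated containments, arbitrary equations and arbitrary regular constraints. Our presentation as a cyclic proof system follows Le and Le's entailment procedure for separation logic [14]. They apply "exclude-the-middle" case splits to the antecedent until the consequent unfolds in only one way. Induction is supplied by back-links that are sound by construction, and completeness by *bad models*, which give distinct values to distinct variables.

We handle strings in three steps. First, we split on the ends of the variables until these ends fall on the boundaries of a block code. The whole sequent can then be recoded, as in Jeż's recompression [11]. Second, we choose the codes so that the consequent keeps polynomially many states. Third, we bound the alphabet. Simply merging similar letters could create a forbidden occurrence, so we construct a bad model in which distinct generators of the solution carry distinct markers.

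**Contributions.**

- We give a terminating, sound and complete cyclic proof system for a logic that includes equations, regular constraints and containment.
- We prove an EXPSPACE upper bound, which also covers replace with a variable pattern.
- We show that one occurrence per existential variable is the limit of decidability.

**Organization.** Section 2 defines the logic and Section 3 gives an overview. Section 4 presents the procedure, and Section 5 states its properties. Section 6 gives applications, Section 7 discusses related work, and Section 8 concludes. Proofs are in the appendix.

## 2 Decidable Fragment MATCH

### 2.1 String Formulas

Let Σ be a finite alphabet. Below, X is a variable and L ⊆ Σ\* is a regular language given by a nondeterministic automaton. Patterns and formulas are

$$\alpha ::= X \mid L \mid \alpha\alpha \mid \alpha+\alpha, \qquad\qquad \Phi ::= \alpha\bowtie\alpha \mid \neg\Phi \mid \Phi\wedge\Phi .$$

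A constant word stands for its singleton language.

### 2.2 Semantics

An assignment σ maps variables to words. A pattern then denotes a language: X denotes {σ(X)}, juxtaposition is concatenation, and + is union. The atom α ⋈ β holds when the two languages intersect.

Thus U ⋈ U′ is a word equation when U and U′ are concatenations of variables and constants. The atom X ⋈ L is membership, and Y ⋈ Σ\*XΣ\* is containment. We write Φ ⊨ Ψ if every assignment satisfying Φ satisfies Ψ.

## 3 Entailment Problem & Overview

> **PROBLEM:** ENT-MATCH
> **INPUT:** An alphabet Σ and MATCH formulas Φ and Ψ.
> **QUESTION:** Is Φ ⊨ Ψ?

The procedure represents the consequent by a graph.

**Definition 3.1 (Sequent).** A *sequent* e over an alphabet Γ and a finite set V of variables has the form (E, h) ⊢ (A, I, F), where:

- E is a finite list of equations over Γ ∪ V.
- h maps Γ ∪ V to a finite monoid M, and is extended multiplicatively to Γ\*.
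- A is a directed graph on a finite set Q of states. Each edge is labelled by a letter or a variable. Edges labelled by variables are called *jumps*, and no jump lies on a cycle.
- I and F are subsets of Q × Q.

A *model* is a map σ: V → Γ⁺ that solves E and satisfies h(σ(X)) = h(X) for all X. A path *spells* the word obtained by applying σ to its label. A *match* is a pair of paths p₁ → q₁ and p₂ → q₂ that spell the same word, with (p₁, p₂) ∈ I and (q₁, q₂) ∈ F. A *counter-model* is a model with no match. The sequent is *valid* if it has no counter-model.

The *weight* of σ is the total length of its values. Let μ(e) be the least weight of a counter-model, or ∞ if e is valid. A *letter path* is a path without jumps, and δ(w) ⊆ Q × Q is the set of pairs joined by a letter path labelled w. The *size* |e| is |Q| plus the number of letter occurrences in E. It does not count the alphabet.

**Lemma 3.2.** There is a nondeterministic polynomial-time translation from Φ, Ψ to sequents such that Φ ⊨ Ψ iff all its outputs are valid. The monoid of each output consists of the Boolean matrices of some polynomial dimension.

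### 3.1 Exclude-the-middle proof system

The consequent "Y contains X" is a disjunction over the unboundedly many positions of Y. We never choose among these positions.

Fix D ⊆ Γ. A *block* is a word in (Γ∖D)D\*. Every word factors uniquely as a word of D\* followed by blocks. Suppose that X begins with a letter outside D and is always followed by such a letter. Then every occurrence of X in a match consists of whole blocks, wherever it lies. We may therefore treat blocks as letters. Case analysis on the antecedent establishes this situation.

There may be infinitely many blocks. Merging those that behave alike preserves the antecedent, but may destroy a counter-model. For example, cd is not a factor of dcc, but becomes one when d is replaced by c. We shall see that, with k variables, k + 1 letters of each kind always suffice.

### 3.2 Cyclic proofs

A *cyclic proof* is a finite tree of sequents. Each node is a valid sequent without variables, or has all its premises as children, or is a leaf linked back to a proper ancestor. A linked leaf must equal its ancestor up to renaming of letters and states. A node may have no premises.

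Cyclic proofs usually need a global trace condition [3]. Here every invalid node with variables has a premise with smaller μ, so no such check is needed.

## 4 Cyclic Entailment Procedure

### 4.1 Proof Search

Let k ≥ 1 bound the number of variables of the root. Let m ≥ 1 bound its number of jumps plus variable occurrences in E. No rule increases these numbers.

Starting from the root, the procedure treats each open leaf e as follows.

1. If e has no variables, evaluate it. Return *invalid* if it is invalid, and close it otherwise.
2. Otherwise, link e back to an ancestor if possible.
3. Otherwise, split e into cases by the strategy below. Apply Fold and then Trim to each case, and attach the results as the premises of e.

It returns *valid* when no open leaf remains. Step 1 only requires comparing constant words and testing reachability in A × A.

**Normalization.** Rule **Mirror** reverses all words in E and all edges of A, swaps I and F, and replaces M by its opposite monoid. It reverses counter-models, and so preserves μ.

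Rule **ExM** is relative to a set D ⊆ Γ. A *D-substitution* θ gives each variable X one of the forms

$$\theta(X)=uXv,\qquad \theta(X)=uv,\qquad \theta(X)=u\neq\varepsilon,$$

where u ∈ D\* and v is a block, both depending on X. The last two forms *eliminate* X. A *case* of e for θ is obtained as follows.

- Apply θ to E.
- Replace each jump labelled X by a path labelled θ(X), with fresh inner states.
- If θ(X) = uXv, choose a new value h′(X) with h(u)h′(X)h(v) = h(X). If X is eliminated, require h(θ(X)) = h(X) and remove X from V.

Every case is in *normal form*: each variable occurrence in E is followed by a letter outside D, and the target of each jump has exactly one outgoing edge, labelled by a letter outside D. An assignment is *aligned* if all its values begin with letters outside D.

**Reduction.** Rule **Fold** transforms a case into a sequent whose letters are the blocks.

- A block v has value h(v) and labels an edge for each pair in δ(v). These edges replace the old letter edges. The jumps, F and the monoid values of the variables are kept.
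- Each side of an equation is a word of D\* followed by blocks and variables. If the two sides of some equation have different initial words of D\*, discard the case. Otherwise delete these words and read the blocks as letters.
- The new I consists of all (q₁, q₂) for which there are (p₁, p₂) ∈ I and u ∈ D\* with (p₁, q₁), (p₂, q₂) ∈ δ(u).
- A state of the case is *dead* if it does not occur in F and all its outgoing edges are labelled by letters of D. Finally, delete the dead states, with their edges and the pairs of I containing them.

Two letters are *twins* if neither occurs in E and they have the same values under h and δ. Rule **Trim** keeps k + 1 letters from each twin class that has more, and deletes the rest of that class with their edges. The result has a finite alphabet and is unique up to renaming.

**Strategy.** We define two kinds of states inductively.

- An *entry state* does not occur in F and has exactly one outgoing edge. This edge is a jump or leads to an entry state.
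- An *exit state* does not occur in I and has exactly one incoming edge. This edge is a jump or comes from an exit state.

The *left items* are the letter occurrences in E and the entry states whose outgoing edge carries a letter. Each item is labelled by its letter. *Right items* are defined in the same way from E and the incoming edges of exit states.

First apply Mirror if there are more right items than left items. Then use one of two modes.

- **Frequent mode.** If some letter d labels at least 2m left items, fix one such d and let D = {d}. Take all cases in which every u and v has length at most the bound N(e) of Lemma 5.4.
- **Boundary mode.** Otherwise, for every B ⊆ Γ with |B| ≤ 2k, let D = Γ∖B. Take all cases in which each θ(X) is Xc or c for some c ∈ B.

### 4.2 Illustrative Example

We show the rules on one case, with D chosen by hand. Let Γ = {a, b}, let M be trivial, and consider

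$$XaY=YaX\ \vdash\ Y\bowtie\Gamma^*X\Gamma^* .$$

Take D = {a}, θ(X) = aXba and θ(Y) = aYba. Write cₙ for the block baⁿ, and let P = {cₙ : n ≥ 1}. Fold produces the equation

$$Xc_3Yc_1=Yc_3Xc_1 .$$

The new consequent says that Yc₁ begins with a word of XP or contains a word of PXP. No position of X in Y has been chosen.

The letters c₂, c₄, c₅, c₆, … are twins, and Trim keeps three of them. The premise has the counter-model X = c₀c₃c₀, Y = c₀. It expands to the counter-model X = abbaaabba, Y = abba of the conclusion.

## 5 Soundness, Completeness, and Complexity

We first describe the effect of each rule on counter-models.

**Lemma 5.1 (ExM).** If σ′ is a counter-model of a case for θ, then σ′∘θ is a counter-model of e. Conversely, in either mode, if the bound N(e) is ignored, every counter-model of e arises in this way from an aligned σ′.

**Lemma 5.2 (Fold).** A discarded case has no aligned counter-model. For any other case, expanding blocks is a bijection from the counter-models of its Fold to its aligned counter-models.

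**Lemma 5.3 (Bad Models).** μ(Trim(e)) = μ(e).

The next lemma makes the frequent mode finitely branching.

**Lemma 5.4 (Small Exponents).** There is a computable bound N(e), exponential in a polynomial of |e|, k, m and log |M|, with the following property. Every premise obtained from a {d}-substitution is also obtained, up to renaming, from one whose words u and v have length at most N(e).

**Proposition 5.5 (Invalidity Preservation).** Let e have a variable. If a premise of e is invalid, so is e. If e is invalid, some premise e′ satisfies μ(e′) < μ(e).

**Lemma 5.6 (Global Soundness).** The root of a cyclic proof is valid.

Termination rests on a polynomial size bound.

**Lemma 5.7 (Size).** Every sequent derived from a root e₀ has size at most |e₀| + 8m(k + 1)².

**Proposition 5.8 (Termination).** The procedure terminates and decides whether its input is valid.

**Theorem 5.9.** ENT-MATCH is decidable. It is in EXPSPACE and is PSPACE-hard. The same holds for satisfiability of MATCH formulas.

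## 6 Applications and Limits

The term replace(S, P, R) denotes S with its first occurrence of P replaced by R, or S itself if P does not occur. With fresh U and W, the equation Z = replace(S, P, R) is expressed by

$$\bigl(\neg(S\bowtie\Sigma^*P\Sigma^*)\wedge Z=S\bigr)\ \vee\ \bigl(S=UPW\wedge Z=URW\wedge\neg(UP\bowtie\Sigma^*P\Sigma^+)\bigr).$$

Since replace is total, we can name each such term by a fresh variable and conjoin its definition. Also, a nonempty X is primitive iff ¬(XX ⋈ Σ⁺XΣ⁺).

**Corollary 6.1.** Satisfiability of quantifier-free string formulas with concatenation, equality, regular membership, contains, replace and primitivity is in EXPSPACE. All string arguments may contain variables.

Call a formula ∃U₁∈L₁ … ∃Uₙ∈Lₙ. C *linear* if C is a conjunction of word equations in which each Uᵢ occurs exactly once. Free variables may repeat. Replacing each Uᵢ by the regular language Lᵢ gives an equivalent MATCH formula.

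**Corollary 6.2.** Whether a MATCH formula entails a disjunction of linear formulas is decidable in EXPSPACE.

A standard encoding of faulty computations, similar to the one in [8], shows that linearity is needed.

**Proposition 6.3.** This problem is undecidable if one quantified variable in each disjunct may occur twice, even when the antecedent is a single regular constraint.

## 7 Related Work

Exclude-the-middle reasoning for entailment goes back to Smallfoot [2], and we use cyclic proofs in the sense of Brotherston [3]. Their combination into a search without back-tracking appears in [14], whose presentation we follow. Le and He [13] applied cyclic proofs to quadratic word equations.

Several ingredients come from the theory of word equations. Popping the ends of variables, recoding, and handling powers by linear arithmetic are due to Jeż [11]. He also applied recompression to automata with compressed labels [10], where the strings are given. Monoid values for regular constraints are standard [6]. Our block code is that of Lazard elimination, and Lemma 5.3 begins with an elementary form of the defect theorem [15]. The new ingredients are the alphabet reduction that creates no matches and the strategy that bounds the consequent.

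The closest results are those on negated containment [1, 5, 9]. In [9], specially chosen long values force occurrences of a variable to line up. Our markers serve a similar purpose, but are attached to generators of the whole solution, which preserves arbitrary equations. For the operation that replaces *all* occurrences, variable patterns lead to undecidability [4].

## 8 Conclusion

Word equations with regular constraints remain decidable when negated containment is added, and more generally under linear existential consequents. We have not closed the gap between PSPACE and EXPSPACE, and we have not implemented the procedure. Length constraints are outside the fragment.

## A Translation to Sequents: Lemma 3.2

Choose truth values for the atoms that make Φ ∧ ¬Ψ true. The entailment fails iff some assignment realises some such choice.

In each true atom, choose one side of every union and replace each occurrence of a language by a fresh variable constrained to that language. This gives the equations E. Let M be the monoid of Boolean matrices indexed by the states of the automata for these languages, taken without ε-edges. Let h(a) be the transition matrix of a.

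Choose h(X) for every variable, subject to its membership constraint if it has one. Among the variables with h(X) = 1, choose those that are to be empty, and erase them everywhere.

For each false atom α ⋈ β, build polynomial-size automata without ε-edges for α and β over Σ ∪ V. Variables are only combined by concatenation and union, so no jump lies on a cycle. Let A be the disjoint union of all these automata. For each false atom, put the pairs of initial states of its two automata into I, and the pairs of final states into F.

A match exists iff one of the atoms chosen to be false holds. Thus the counter-models are exactly the assignments that realise all the choices. ∎

## B Soundness and Completeness of the Rules

### B.1 Proof of Lemma 5.1

Fresh states have one incoming and one outgoing edge, and occur in neither I nor F. Hence the matches of σ′ in the case correspond to the matches of σ′∘θ in e. Likewise, σ′ solves the substituted equations iff σ′∘θ solves E. The conditions on h′ ensure that a model σ′ gives σ′∘θ the required monoid values. This proves the first claim.

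Now let σ be a counter-model of e. In frequent mode, factor each σ(X) as a word u ∈ D\* followed by blocks, and let v be the last block if there is one. Let θ(X) be u, uv or uXv according as there are zero, one or more blocks. In the third situation, σ′(X) is the product of the blocks before v.

In boundary mode, let B consist of the first and last letters of the values of σ, and use the same factorisation. Then u = ε and v is one letter of B.

In both modes σ′ is aligned, and we take h′(X) = h(σ′(X)). ∎

### B.2 Proof of Lemma 5.2

Let η expand blocks into words. It is injective, and its image consists of ε and the words that begin outside D. So τ ↦ η∘τ is a bijection from assignments over blocks to aligned assignments. It preserves monoid values.

By the normal form, each equation reads uU = u′U′, where u, u′ ∈ D\* and U, U′ are products of blocks and variables. Under an aligned assignment, u and u′ are the longest prefixes in D\* of the two sides. Hence η∘τ solves the equation iff u = u′ and τ solves U = U′.

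A match of τ expands to a match of η∘τ. To see this, expand each block edge into a letter path, and prepend the paths that witness membership in the new I.

Conversely, suppose a match of η∘τ spells u·η(w), with u ∈ D\*. Each jump on either path covers an interval of this word. The interval begins with a letter outside D, by alignment. It is followed by such a letter or by the end of the word, by the normal form. So it consists of whole blocks, and these spell τ(X), where X labels the jump.

On each path, therefore, u and the blocks not covered by jumps are read by letter edges. Remove the part that reads u, and contract the part that reads each such block. Every state that remains on the path is followed by a jump or by a letter outside D, or else occurs in F. So none is dead, and we obtain a match of τ. ∎

### B.3 Proof of Lemma 5.3

Let σ be a counter-model of Trim(e), and suppose it has a match in e. A deleted letter in the matched word is not covered by a jump on either path. Replacing each such letter by a kept twin gives a match in Trim(e), a contradiction. Hence μ(e) ≤ μ(Trim(e)).

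For the converse, let σ be a counter-model of e. We construct a counter-model of Trim(e) of the same weight.

**Generators.** Let W consist of the values of σ and the letters occurring in E. While the current set contains words x and xy with y ≠ ε, replace xy by y. The total length decreases and the cardinality does not grow. We end with a prefix code G such that W ⊆ G\* and |G| ≤ |W|. Every letter of E belongs to G. So G has at most k other elements, which we call g₁, g₂, ….

**Markers.** Call a letter *large* if it belongs to a twin class with more than k + 1 members. Give the kept letters of each such class the indices 0, …, k. Obtain f(gᵢ) from gᵢ by replacing

- its first large letter, if any, by the kept twin of index i, and
- every later large letter by the kept twin of index 0.

Let f fix the letters of E. Since G is a code, f extends to a morphism on G\*. It preserves lengths and changes letters only into twins. Thus σ′ = f∘σ is a model of Trim(e) with the same weight as σ.

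**Claim.** Let x, y ∈ G\*. If the prefix of f(x) of length ℓ occurs in f(y) at offset o, then the prefix of x of length ℓ occurs in y at offset o.

Fix a position t ≤ ℓ. If x[t] is not large, then f(y)[o+t] = f(x)[t] = x[t] is not large. So f did not change this position of y, and y[o+t] = x[t].

If x[t] is large, it lies in a factor gᵢ of the G-factorisation of x. Let t₀ ≤ t be the first large position of that factor. The letter f(y)[o+t₀] = f(x)[t₀] has index i. In f(y), index i appears only at the first large position of a factor gᵢ. So the two copies of gᵢ line up, and again y[o+t] = x[t]. This proves the claim.

**No match is created.** Suppose σ′ has a match spelling w′. For each jump on either path, with label X, overwrite the interval it covers by σ(X). Leave all other positions unchanged.

These instructions are consistent. If two intervals intersect, their intersection is a prefix of one of them, and the claim shows that both write the same letters there.

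The resulting word differs from w′ only by twins, so every letter edge of the two paths can be relabelled accordingly. This gives a match of σ, a contradiction. ∎

## C Small Exponents: Lemma 5.4

Each θ(X) has the form dⁱXcdʲ, dⁱcdʲ or dⁱ. Fix the forms, the letters c, and which exponents are zero. Let z be the vector of the remaining exponents. It has at most 2k entries, all positive.

Choose 1 ≤ π ≤ |M|·2^(|Q|²) such that the π-th power of (h(d), δ(d)) is idempotent. Put

$$H=(4m+2)\pi,\qquad H'=H+(k+1)\pi .$$

**Paths labelled by powers of d.** In the graph of the case, draw each inserted nonempty run of d as one *long edge*. Call the result the *skeleton*. It contains all states that are not dead. Neither the skeleton nor its set of dead states depends on z. It has at most 2m long edges, and none lies on a cycle, because no jump of e does.

A letter path labelled dⁿ between skeleton states therefore consists of distinct long edges and at most 2m + 1 stretches of old edges. For fixed endpoints, the set of possible lengths of a stretch is π-periodic from π on.

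A sum S of at most 2m + 1 such sets is π-periodic from H on. Indeed, any representation of a number at least H has a summand at least 2π, which may be increased or decreased by π.

Consequently, for skeleton states p and q, the set {n : (p, q) ∈ δ(dⁿ)} in the case is a finite union of sets ℓ(z) + S. Here ℓ is the total length of a set of long edges, and S is π-periodic from H on. The list of pairs (ℓ, S) does not depend on z.

Define the *profile* of n to be h(dⁿ) together with the restriction of δ(dⁿ) to the skeleton. After Fold, the value and edges of a block cdⁿ depend only on c and this profile. The new I depends only on the set of all profiles.

**Equivalent vectors.** Let Λ consist of the following affine functions of z: zero, the entries of z, the total lengths of sets of long edges, and the lengths of the maximal runs of d in the substituted equations. Their coefficients lie between 0 and m, and their constant terms between 0 and |e|.

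Write z ∼ z′ if the two vectors are congruent modulo π and each difference of two functions in Λ is

- equal at z and z′, or
- greater than H′ at both, or
- less than −H′ at both.

We show that equivalent vectors give the same premises up to renaming. Let 0 = v₀ < … < vᵣ be the values of Λ at z, and put vᵣ₊₁ = ∞. At z′ the functions have the same order and coincidences, with values v′₀ < … < v′ᵣ. Corresponding gaps are equal or both exceed H′.

Let 0 ≤ t ≤ H′ with t < vᵢ₊₁ − vᵢ. For each ℓ ∈ Λ, the numbers vᵢ + t − ℓ(z) and v′ᵢ + t − ℓ(z′) are equal, or both negative, or both at least H and congruent modulo π. So vᵢ + t has the same profile for z as v′ᵢ + t has for z′.

This pairs off the blocks with these exponents, preserving values and edges. The blocks in the equations have t = 0 and correspond under the pairing. The comparison of the initial runs of d also has the same outcome for z and z′.

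It remains to consider offsets t > H′ inside a gap. For t ≥ H, the profile within that gap depends only on t modulo π. Each residue already occurs at least k + 1 times in [H, H′], and those blocks do not occur in the equations. So the later offsets contribute no new profile, and Trim may delete all their blocks.

Finally, the admissible values h′(X) agree for z and z′, since corresponding exponents give the same value under h.

**A small representative.** Write z = z₀ + πy, with the entries of z₀ in [1, π] and y ≥ 0. The equivalence class of z is described by linear inequalities in at most 2k integer unknowns. Their coefficients and constants are bounded by π times a polynomial in |e|, k and m.

We use [18, Theorem 17.1]: if an integer system Cy ≤ b in s unknowns has an integer solution, it has one with entries of absolute value at most (s + 1)Δ, where Δ is the largest absolute value of a subdeterminant of [C b]. Here the subdeterminants have order at most 2k + 1, however many inequalities there are. This gives the stated bound N(e). ∎

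## D Global Soundness

**Proof of Proposition 5.5.** The first statement follows from Lemmas 5.3, 5.2 and 5.1, in that order.

For the second, take a counter-model of least weight. Lemma 5.1 gives an aligned counter-model of a case. Its weight is smaller, since each variable loses at least one letter. Fold does not increase the weight, and Trim preserves μ. By Lemma 5.4, the resulting sequent is among the premises up to renaming. ∎

**Proof of Lemma 5.6.** Suppose the tree contains an invalid node, and choose one with least μ. If it is a linked leaf, pass to its ancestor, which has the same μ. The node now has all its premises as children. One of them has smaller μ by Proposition 5.5, a contradiction. ∎

## E Proofs of Termination

### E.1 Proof of Lemma 5.7

Let core(e) be the number of states that are neither entry nor exit states. Mirror preserves size and core. So assume that e has λ left items and at most λ right items. Let e′ be a premise obtained with the set D, and let λ_D count the left items labelled in D.

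**(a) |e′| ≤ |e| + 2m − λ_D.**

The letter occurrences in the folded equations correspond to the occurrences of letters outside D in the case. Each variable occurrence contributes at most one new such letter.

Each jump contributes at most two fresh states that are not dead: the source of the new jump, and the source of the edge labelled outside D. Every old entry state whose edge is labelled in D is dead. This proves (a).

**(b) If no variable is eliminated, core(e′) ≤ core(e).**

Under ExM, fresh states before a jump are entry states, and fresh states after it are exit states. Old entry and exit states keep their status. By the normal form, Fold keeps both ends of every jump. We check that surviving entry and exit states keep their status under Fold, by induction on their distance from the jump.

Let p be a surviving entry state. If its edge is a jump, this remains its only outgoing edge. Otherwise its edge carries a letter outside D. Follow the unique path from p through this letter and the maximal run of letters of D after it. It ends at a surviving entry state p⁺ nearer to the jump, and its intermediate states are dead. So after Fold the only outgoing edge of p leads to p⁺. The set F is unchanged.

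Let q be a surviving exit state. Every letter path into q starts at an exit state, so q does not occur in the new I. If its incoming edge is a jump, this remains its only incoming edge. Otherwise, consider the unique letter path from a jump target to q. By the normal form, its first letter is outside D. Its last letter outside D starts at a surviving exit state nearer to the jump. After Fold, the only edge into q comes from that state.

Trim does not delete the distinguished edge of an entry or exit state, since a distinct twin of its letter would label a second such edge. This proves (b).

**The bound.** Put T = (4k + 2)m and K = 2T + 4m = 8m(k + 1).

Suppose λ ≥ T. In frequent mode, λ_D ≥ 2m by the choice of d. In boundary mode, at most 2k·2m left items are labelled in B, so again λ_D ≥ 2m. By (a), |e′| ≤ |e|.

Suppose λ < T. At most 2m entry or exit states have a jump as their distinguished edge. Hence |e| ≤ core(e) + 2T + 2m, and (a) gives |e′| ≤ core(e) + K. In both situations,

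$$|e'|\le\max\bigl(|e|,\ \mathrm{core}(e)+K\bigr).$$

We conclude by induction along a branch that, after j variables have been eliminated,

$$\mathrm{core}(e)\le |e_0|+jK,\qquad |e|\le |e_0|+(j+1)K .$$

The previous inequality preserves the second bound. The first follows from (b) when no variable is eliminated, and from core(e′) ≤ |e′| ≤ |e₀| + (j + 1)K otherwise. Since j ≤ k, the lemma follows. ∎

### E.2 Proof of Proposition 5.8

Let s be the bound of Lemma 5.7. A trimmed sequent has at most s + (k + 1)·|M|·2^(s²) letters. So only finitely many sequents arise up to renaming.

Each node has finitely many cases, and their premises are computable without listing the infinite alphabet of Fold. We only need the folded equations, the new I, and the size of each twin class up to k + 1.

- In frequent mode, Appendix C shows that the exponents n ≤ vᵣ + H′ suffice.
- In boundary mode, the case has at most s + m states. The pairs (h(w), δ(w)) lie in a monoid of size R ≤ |M|·2^((s+m)²), from which we compute the new I. The blocks with a given value and given surviving edges are accepted by a deterministic automaton with R + 2 states. By pumping, it accepts at least t words iff it accepts at least t words of length at most (t + 1)(R + 2). Counting up to t = s + k + 1 is enough, even after excluding the blocks that occur in the equations.

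The tree is thus finitely branching, and no branch continues past a repetition. By König's lemma the procedure stops. The answer *valid* is correct by Lemma 5.6, and the answer *invalid* by Proposition 5.5. ∎

## F Complexity Analysis: Theorem 5.9

By Proposition 5.5, a sequent is invalid iff some chain of premises leads from it to an invalid sequent without variables. Guess an output of Lemma 3.2 and then such a chain, storing only the current sequent.

The numbers s, k, m and log |M| are polynomial in the input length. So every sequent, every case, and each computation in Appendix E.2 fits in exponential space. Savitch's theorem and closure under complement give membership in EXPSPACE.

A formula is unsatisfiable iff it entails X ⋈ ∅, so the bound also holds for satisfiability. Formulas X ⋈ L₁ ∧ … ∧ X ⋈ Lₙ express nonemptiness of an intersection of automata, which is PSPACE-hard [12]. ∎

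## G Proof of Proposition 6.3

Take a two-counter machine with transition set T. Let R be the regular language of words

$$t_1a^{i_1}b^{j_1}\cdots t_na^{i_n}b^{j_n}\#$$

in which t₁ … tₙ is a control path from the initial state to the halting state, i₁ = j₁ = 0, and each pair (iᵣ, jᵣ) passes the zero and nonzero tests of tᵣ. Such a word encodes a halting run iff all its counter updates are correct.

Let a transition t change the first counter by γ ∈ {−1, 0, 1}. A word Y ∈ R updates this counter incorrectly after some occurrence of t iff

$$\exists Z\in a^*.\quad Y\bowtie\Sigma^*\,t\,Z\,L\,b^*\,T\,Z\,L'\,(\Sigma\setminus\{a\})\,\Sigma^*$$

holds for one of the two choices

$$(L,L')=(\{\varepsilon\},\{a^q:q\ne\gamma\}),\qquad (L,L')=(\{a^p:p\ne-\gamma\},\{\varepsilon\}).$$

For the second counter, use Z ∈ b\*, the corresponding subsets L and L′ of b\*, and the pattern

$$\Sigma^*\,t\,a^*\,Z\,L\,T\,a^*\,Z\,L'\,(T\cup\{\#\})\,\Sigma^* .$$

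Replace each language occurrence by its own quantified variable. Then Z is the only repeated variable in each formula, and it occurs twice. The constraint Y ∈ R entails the disjunction of these formulas iff the machine does not halt. ∎
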